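\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\Del}{\Delta}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\title{Closed negatively curved manifolds\\ with nonlinear fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $d\ge 9$ and $\eps>0$ we produce a closed Riemannian $d$-manifold with sectional curvature in $[-4-\eps,-1]$ whose fundamental group is not linear over any field. These groups are large, and for $d\ge 11$ they are residually finite.
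\end{abstract}

\section{Introduction}

Call a group \emph{nonlinear} if there is no field $F$ and no $m$ for which it embeds in $\GL_m(F)$. Canary, Stover and Tsouvalas \cite[Thm.\ 1.1]{CST} found, for each $n\ge0$, a nonlinear hyperbolic group that is large, torsion-free and one-ended, has a finite $K(\pi,1)$ and first betti number $n$, and maps onto the free group $F_n$. The purpose of this note is to show that nonlinearity already occurs among the groups on which the notion of hyperbolicity was modelled, namely the fundamental groups of closed Riemannian manifolds of negative curvature.

\begin{thm}\label{closed}
Let $n\ge0$, $d\ge 9$ and $\eps>0$. There is a closed Riemannian $d$-manifold with sectional curvature in $[-4-\eps,-1]$ whose fundamental group is nonlinear, is large, and maps onto $F_n$. If $d\ge 11$, this group can also be taken to be residually finite.
\end{thm}

Such a group is automatically hyperbolic, torsion-free and one-ended, and the manifold is a finite $K(\pi,1)$. If a convex boundary is allowed, we can prescribe the first betti number as well, and so retain every conclusion of \cite[Thm.\ 1.1]{CST}.

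\begin{thm}\label{convex}
Let $n\ge0$, $d\ge 9$ and $\eps>0$. There is a compact Riemannian $d$-manifold with strictly convex boundary and sectional curvature in $[-4-\eps,-1]$ whose fundamental group is nonlinear, residually finite, large and one-ended, has first betti number $n$, and maps onto $F_n$.
\end{thm}

We start with two closed quaternionic hyperbolic manifolds $M_1,M_2$ of real dimension $8$ and identify a closed geodesic of $M_1$ with one of $M_2$. Superrigidity makes the resulting group nonlinear when the two geodesics have different lengths. The same mismatch is what stands in the way of a Riemannian metric, since in negative curvature freely homotopic closed geodesics coincide.

To get around this, we take the geodesics to have very wide tubular neighborhoods and discard the cores of the tubes. We deform what is left of each tube until its inner part is nearly real hyperbolic. After thickening $M_1$ and $M_2$ to dimension $d$, we attach these inner parts to a nearly real hyperbolic solid torus, close to its boundary at infinity, where no constraint on lengths survives. This proves Theorem \ref{convex}. Ontaneda's Riemannian hyperbolization \cite{Ont} then caps off the boundary. Neither the dimension $9$ nor the pinching can be improved for groups of this kind: one cannot even take $\eps=0$ (Proposition \ref{sharp}).

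Nonlinear hyperbolic groups first appeared in print in work of M.\ Kapovich \cite{Kap}. Following \cite{CST}, Tholozan and Tsouvalas showed that cyclic amalgams of the above type are nonlinear \cite{TT1} and can be residually finite \cite{TT2}. The group theory used here is theirs, up to a routine extension. Very recently OpenAI announced a hyperbolic group that is not residually finite, and hence is nonlinear \cite{OAI}; see also Sandhu--Thom \cite{ST}. None of these constructions provides a negatively curved Riemannian manifold. Relative strict hyperbolization \cite{Bel07} places such groups inside hyperbolic fundamental groups of closed aspherical manifolds, but it does not provide the metric either.

On the Riemannian side, Lafont and Ruffoni \cite{LR1} proved that the closed manifolds obtained by strict hyperbolization have \emph{linear} fundamental groups. Nguyen Phan \cite{NP} used Ontaneda's work to realize a given nonpositively curved manifold as a hypersurface in a closed one. Lafont and Ruffoni \cite{LR2} applied her construction to quaternionic lattices and obtained residually finite negatively curved examples in dimensions at least $9$. Our last step follows these two papers. What is new is the Riemannian thickening of the amalgam in \S\ref{sec:metrics}. To our knowledge, Theorem \ref{closed} gives the first closed negatively curved Riemannian manifolds whose fundamental groups are known to be nonlinear.

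The groups are defined in \S\ref{sec:groups} and the metrics in \S\ref{sec:metrics}. In \S\ref{sec:hyp} we state what we need about hyperbolization, and \S\ref{sec:proofs} contains the proofs of the theorems and of their sharpness.

\section{The groups}\label{sec:groups}

Throughout, $G=\Sp(2,1)\subset\GL_{12}(\R)$, and $X$ is the quaternionic hyperbolic plane, scaled so that its sectional curvatures fill out $[-4,-1]$. Superrigidity enters through the following result.

\begin{thm}[Tholozan--Tsouvalas \cite{TT1}; see {\cite[\S2]{TT2}}]\label{TT}
Let $\Del_1,\Del_2$ be lattices in $G$, and let $\delta_i\in\Del_i$ be elements of infinite order with different translation lengths on $X$. Then $\Del_1*_{\delta_1=\delta_2}\Del_2$ is nonlinear.
\end{thm}

Fix a torsion-free cocompact lattice in $G$. Let $\cO$ be the finitely generated ring generated by its matrix entries and let $\fm\subset\cO$ be a maximal ideal. The field $\cO/\fm$ is finite, say of characteristic $p$, and $\bigcap_j\fm^j=0$. Write $\Gam(j)$ for the kernel of reduction of the lattice modulo $\fm^j$, and set $\Gam=\Gam(1)$. The $\Gam(j)$ are finite index normal subgroups of $\Gam$ with trivial intersection, and $\Gam(j)/\Gam(j+1)$ has exponent dividing $p$.

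\begin{lem}\label{tubes}
Let $\gam\in\Gam$ be primitive, with axis $L$, and let $n\ge0$ and $\rho>0$. There are $g_0=1,g_1,\dots,g_n\in\Gam$ such that, for all large $j$, the lines $g_lL$ project to $n+1$ closed geodesics in $X/\Gam(j)$ with disjoint embedded tubular neighborhoods of radius $\rho$.
\end{lem}

\begin{proof}
The set $\Phi=\{g\in\Gam: d(L,gL)\le2\rho\}$ is a finite union of double cosets $\langle\gam\rangle f\langle\gam\rangle$. Since $\Gam(j)$ is normal, it suffices to arrange that
\[
\Phi\cap\Gam(j)\subset\langle\gam\rangle\qquad\text{and}\qquad g_l^{-1}g_{l'}\notin \Phi\,\Gam(j)\quad\text{for } l<l'.
\]
If $\langle\gam\rangle f\langle\gam\rangle$ meets $\Gam(j)$, then $[f,\gam]\in\Gam(j)$. For large $j$ this forces $[f,\gam]=1$, so $f\in\langle\gam\rangle$. This is the first condition.

For the second, let $c(g)$ be the characteristic polynomial of $\gam g\gam g^{-1}$. It is constant on double cosets of $\langle\gam\rangle$, so $c(\Phi)$ is finite. It is not constant on $G$, because $\gam g\gam g^{-1}$ is loxodromic for $g=1$ and elliptic when $g$ reverses $L$. As $G$ is connected, $c^{-1}(c(\Phi))$ is a proper Zariski closed subset of $G$. By the Borel density theorem we may choose the $g_l$ successively so that $c(g_l^{-1}g_{l'})\notin c(\Phi)$ for $l<l'$. These finitely many inequalities persist modulo $\fm^j$ for large $j$.
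\end{proof}

Now fix primitive elements $\gam_1,\gam_2\in\Gam$ with different translation lengths. The order of $\gam_i$ in $\Gam/\Gam(j)$ starts at $1$, is multiplied by $1$ or $p$ at each step, and is unbounded. So for every power $a$ of $p$ there are terms $\Del_1(a),\Del_2(a)$ of the sequence $\Gam(j)$ with
\[
\Del_i(a)\cap\langle\gam_i\rangle=\langle\gam_i^a\rangle ,
\]
and their levels $j$ tend to infinity with $a$.

Given $n$ and $\rho$, apply Lemma \ref{tubes} to each $\gam_i$ to get elements $g_{i,l}$, and take $a$ large enough that its conclusion holds for $\Del_i=\Del_i(a)$. Put $M_i=X/\Del_i$ and $\delta_{i,l}=g_{i,l}\gam_i^ag_{i,l}^{-1}$, and define
\[
\Lam_n=\big\langle\, \Del_1,\Del_2,t_1,\dots,t_n\ \big|\ \delta_{1,0}=\delta_{2,0},\ \ t_l\delta_{1,l}t_l^{-1}=\delta_{2,l}\ \ (1\le l\le n)\,\big\rangle .
\]
This is the fundamental group of a graph of groups with two vertices and $n+1$ edges. We say that it has \emph{width} $\rho$.

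\begin{prop}\label{groups}
The group $\Lam_n$ is nonlinear, residually finite, large and one-ended. It has first betti number $n$ and maps onto $F_n$.
\end{prop}

\begin{proof}
It contains $\Del_1*_{\delta_{1,0}=\delta_{2,0}}\Del_2$, so it is nonlinear by Theorem \ref{TT}. It is one-ended because the vertex groups are one-ended and the edge groups are infinite. Killing the vertex groups gives a map onto $F_n$. They have finite abelianization by Property (T), so the first betti number is $n$.

For the rest we argue as in \cite{TT2}. If $a'>a$ is a power of $p$, every $\delta_{i,l}$ has order $a'/a$ in $\Del_i/\Del_i(a')$. Hence $\Lam_n$ maps onto the fundamental group $Q(a')$ of a graph of finite groups with these vertex groups and with cyclic edge groups of order $a'/a$. The group $Q(a')$ is virtually free. An element of $\bigcap_{a'}\langle\delta_{i,l}\rangle\Del_i(a')$ commutes with $\delta_{i,l}$, whose centralizer in $\Del_i$ is $\langle\delta_{i,l}\rangle$. So this intersection is $\langle\delta_{i,l}\rangle$.

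It follows that a given nontrivial reduced word of $\Lam_n$ remains reduced and nontrivial in $Q(a')$ for large $a'$, which proves residual finiteness. It also follows that the indices of the edge groups of $Q(a')$ in its vertex groups tend to infinity. So $Q(a')$ is eventually not virtually cyclic, and $\Lam_n$ is large.
\end{proof}

\section{The metrics}\label{sec:metrics}

Fix $0<\eps<1$, and call a metric \emph{pinched} if its sectional curvatures lie in $[-4-\eps,-1+\eps]$.

Let $Y$ be the interior of a compact manifold $\overline Y$, and let $x$ be a boundary defining function. A metric $g$ on $Y$ is \emph{asymptotically hyperbolic} if $x^2g$ extends to a smooth Riemannian metric $\bar g$ on $\overline Y$ with $|dx|_{\bar g}=1$ along the boundary. This condition does not depend on $x$, and it implies completeness. We write $\partial_\infty Y$ for $\partial\overline Y$. The goal of this section is the following.

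\begin{prop}\label{thick}
Let $d\ge9$. There is $\rho>0$ such that every group $\Lam_n$ of width $\rho$ is the fundamental group of a pinched asymptotically hyperbolic $d$-manifold $Y$. Moreover:
\begin{enumerate}
\item if $d\ge11$, then $\partial_\infty Y$ is connected and $\pi_1(\partial_\infty Y)\to\pi_1(\overline Y)$ is an isomorphism;
\item if $d=9$, then $\partial_\infty Y$ has three components, with fundamental groups $\Del_1$, $\Del_2$ and $\Lam_n$.
\end{enumerate}
\end{prop}

We begin with two standard tools. The first is a form of the warping trick of Farrell and Jones \cite{FJ1}.

\begin{lem}\label{warp}
Let $(Y,g)$ be pinched and asymptotically hyperbolic, and let $x$ be the coordinate of a collar $\partial_\infty Y\times[0,1)$. For any metric $h$ on $\partial_\infty Y$, there is a pinched metric on $Y$ that equals $x^{-2}(dx^2+h)$ for all small $x$.
\end{lem}

\begin{proof}
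Fix a smooth $\psi_0:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For small $\eta>0$ let $\psi(x)=\psi_0(\eta\log(x/\eta))$, so that $|x\psi'|+|x^2\psi''|=O(\eta)$. Define $\bar g'$ by interpolating the dual metrics,
\[
(\bar g')^{-1}=(1-\psi)\,\bar g^{-1}+\psi\,(dx^2+h)^{-1},
\]
and put $g'=x^{-2}\bar g'$. Then $g'=g$ for $x\ge\eta$, and $|dx|^2_{\bar g'}=1+O(\eta)$ for $x\le\eta$.

At a point with $x=x_0\le\eta$, take a chart from a fixed finite atlas of the collar and dilate it by $1/x_0$. In the new coordinates $g'=x^{-2}Q$, where the matrix $Q$ stays in a fixed compact set of positive definite matrices and has first and second derivatives $O(\eta)$ at the point. For constant $Q$, the metric $x^{-2}Q$ has constant curvature $-|dx|_Q^2$. So $g'$ has curvature $-1+O(\eta)$ for $x\le\eta$.
\end{proof}

The second tool is hyperbolic extension. For $k\ge1$ let
\[
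S^k_+=\{(\xi,\omega)\in\R\times\R^k:\xi^2+|\omega|^2=1,\ \xi>0\},
\]
with its round metric $g_{S^k}$. For a Riemannian manifold $M$ set
\[
E_k(M)=\big(M\times S^k_+,\ \xi^{-2}(g_M+g_{S^k})\big).
\]
Equivalently, $E_k(M)$ is the warped product $\cosh^2(s)\,g_M+g_{\mathbb H^k}$, where $s$ is the distance to a base point of real hyperbolic $k$-space. By the warped product formula \cite{BO}, each sectional curvature of $E_k(M)$ is a convex combination of $-1$ and a sectional curvature of $M$. Thus $E_k(M)$ is pinched if $M$ is. When $M$ is closed, $E_k(M)$ is asymptotically hyperbolic, with boundary $M\times S^{k-1}$ at infinity.

For any Riemannian manifold $(S,h)$, the substitution $(x,w)=e^{-r}(\xi,\omega)$ gives
\begin{equation}\label{polar}
\frac{dx^2+|dw|^2+h}{x^2}=\frac{(dr^2+e^{2r}h)+g_{S^k}}{\xi^2}.
\end{equation}
It identifies $S\times\{x>0,\ x^2+|w|^2\le e^{-2r_1}\}$ isometrically with $E_k$ of $(S\times[r_1,\infty),\,dr^2+e^{2r}h)$. For finite $r$ this change of coordinates extends to a diffeomorphism up to $\xi=0$.

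\medskip

We turn to quaternionic tubes. In horospherical coordinates,
\[
X=\big(\cN\times\R,\ dt^2+e^{2t}g_\fh+e^{4t}g_\fz\big).
\]
Here $\cN$ is the quaternionic Heisenberg group. Its Lie algebra is $\fn=\fh\oplus\fz$, with $\dim\fh=4$ and center $\fz=[\fh,\fh]$ of dimension $3$. The left invariant tensors $g_\fh$ and $g_\fz$ are inner products on $\fh$ and $\fz$, extended by zero. Choose orthonormal bases $A_j$ of $\fh$ and $Z_m$ of $\fz$, and write $[A_i,A_j]=\sum_m c_{ij}^mZ_m$.

Let $\mathfrak s(b,\mu)$ have an orthonormal basis $e_0,e_j,f_m$ whose only nonzero brackets are
\begin{equation}\label{model}
[e_0,e_j]=-e_j,\qquad [e_0,f_m]=-\mu f_m,\qquad [e_i,e_j]=b\sum_m c_{ij}^mf_m\qquad(i,j\ge1).
\end{equation}
This is a metric Lie algebra if $b=0$ or $\mu=2$. The left invariant metric of $\mathfrak s(0,1)$ is that of real hyperbolic space, and that of $\mathfrak s(1,2)$ is the metric of $X$.

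\begin{lem}\label{homog}
The sectional curvatures of $\mathfrak s(0,\mu)$ for $1\le\mu\le2$, and of $\mathfrak s(b,2)$ for $0\le b\le1$, lie in $[-4,-1]$.
\end{lem}

\begin{proof}
Identify $e_0^\perp$ with $\fn$. The hypersurfaces orthogonal to $e_0$ have shape operator $D$, equal to $1$ on $\fh$ and $\mu$ on $\fz$. In the given frame their intrinsic connection is proportional to $b$, and their intrinsic curvature is proportional to $b^2$. Write a bivector as $\sigma+e_0\wedge\tau$, with $\sigma\in\wedge^2\fn$ and $\tau\in\fn$. By the Gauss, Codazzi and Riccati equations, the curvature form takes on it the value
\[
\kappa_b(\sigma,\tau)=b^2I(\sigma)+b\,C(\sigma,\tau)-\langle(\wedge^2D)\sigma,\sigma\rangle-|D\tau|^2,
\]
where $I$ is quadratic, $C$ is bilinear, and neither depends on $b$. The eigenvalues of $\wedge^2D$ and $D^2$ lie in $[1,4]$, which settles the case $b=0$.

For $\mu=2$, rewrite the formula as
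\[
-\kappa_b(\sigma,\tau)=-\kappa_1(b\sigma,\tau)+(1-b^2)\langle(\wedge^2D)\sigma,\sigma\rangle .
\]
A decomposable bivector has the form $(v_1+\lambda e_0)\wedge v_2$ with $v_1,v_2\in\fn$. In that case $b\sigma+e_0\wedge\tau=(bv_1+\lambda e_0)\wedge v_2$ is decomposable too. Since $\kappa_1$ is the curvature form of $X$, the first term on the right is between $1$ and $4$ times $b^2|\sigma|^2+|\tau|^2$. The second is between $1$ and $4$ times $(1-b^2)|\sigma|^2$. Their sum is therefore between $1$ and $4$ times $|\sigma|^2+|\tau|^2$.
\end{proof}

Let $\gam\in G$ be loxodromic, with translation length $\ell$. After conjugation it acts by $(y,t)\mapsto(\phi(y),t-\ell)$. Here $\phi$ is the automorphism of $\cN$ that scales $\fh$ by $e^\ell$ and $\fz$ by $e^{2\ell}$, composed with a rotation from a connected compact group preserving $g_\fh$ and $g_\fz$. Consequently
\[
S=(\cN\smallsetminus\{1\})/\langle\phi\rangle\cong S^1\times S^6,
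\]
with $\gam$ generating $\pi_1(S)$.

For $z\in\fh$ and $z'\in\fz$ put $\nu(\exp(z+z'))=(|z|^4+|z'|^2)^{1/4}$. Then $\nu\circ\phi=e^\ell\nu$, so $r=t+\log\nu$ is $\gam$-invariant. This identifies the complement of the core geodesic in $X/\langle\gam\rangle$ with $S\times\R$, and the union of the core with $\{r\le R\}$ is compact for every $R$. In these coordinates the metric is
\[
g=(dr-\alpha)^2+e^{2r}h_\fh+e^{4r}h_\fz,
\]
where $\alpha=d\log\nu$, $h_\fh=\nu^{-2}g_\fh$ and $h_\fz=\nu^{-4}g_\fz$ all descend to $S$. Let $h=h_\fh+h_\fz$, a Riemannian metric on $S$.

The next lemma is an analogue for tubes of the deformations that Farrell--Jones \cite{FJ2} and Aravinda--Farrell \cite{AF} carry out on balls.

\begin{lem}\label{interp}
For every sufficiently large $r_1$ there are $R>r_1+2$ and a pinched metric $g'$ on $S\times[r_1,\infty)$ such that $g'=dr^2+e^{2r}h$ for $r\le r_1+1$ and $g'=g$ for $r\ge R-1$.
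\end{lem}

\begin{proof}
Let $\eta>0$ be small. Choose a smooth function $u$ on $[r_1,\infty)$ with $|u'|\le\eta$ that equals $-1$ on $[r_1,r_1+1]$, then increases to $0$, then takes values in $[0,\eta]$, and vanishes beyond some $r_2$. By adjusting the third stage we may assume that $\int_{r_1}^\infty u=r_1$. Set
\[
b(r)=\exp\Big(-r_1+\int_{r_1}^r u\Big),\qquad \mu(r)=2+u(r).
\]
Then $e^{-r}\le b\le1$, with $b=e^{-r}$ for $r\le r_1+1$ and $b=1$ for $r\ge r_2$. At each $r$, one of the following holds:
\begin{equation}\label{cases}
b\le e^{-r_1}\ \text{ and }\ 1\le\mu\le2,\qquad\text{or}\qquad 2\le\mu\le2+\eta .
\end{equation}
In particular $\mu'$ and $b'=ub$ are $O(\eta+e^{-r_1})$.

Let $\chi$ be a translate of a fixed cutoff function, with $\chi=0$ for $r\le r_2$ and $\chi=1$ for $r\ge r_2+1$. Put $R=r_2+2$ and
\[
g'=(dr-\chi\alpha)^2+e^{2r}h_\fh+b^2e^{4r}h_\fz .
\]
This has the required form at both ends, so only its curvature remains to be checked.

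We work over a compact subset of $\cN\smallsetminus\{1\}$ that maps onto $S$. For a vector field $T$ there, write $\widehat T=T+\chi\,\alpha(T)\partial_r$. An orthonormal frame for $g'$ is
\[
e_0=\partial_r,\qquad e_j=e^{-r}\,\widehat{\nu A_j},\qquad f_m=b^{-1}e^{-2r}\,\widehat{\nu^2Z_m}.
\]
The bracket $[\nu A_i,\nu A_j]$ equals $\sum_mc_{ij}^m\nu^2Z_m$ plus a combination of $\nu A_i$ and $\nu A_j$. The bracket of any other two of the fields $\nu A_j,\nu^2Z_m$ is a combination of those two fields. All the coefficients are smooth and independent of $r$. Both scale factors $e^{-r}$ and $b^{-1}e^{-2r}$ are at most $e^{-r}$, and their logarithmic derivatives are $-1$ and $-\mu$.

It follows that the frame satisfies \eqref{model}, with $b=b(r)$ and $\mu=\mu(r)$, up to errors in the structure functions that are $O(e^{-r})$. The derivatives of these errors along the frame are also $O(e^{-r})$, and the implied constants do not depend on $\eta$ or $r_1$.

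By \eqref{cases}, at each point the structure functions are within $O(\eta+e^{-r_1})$ of the structure constants of one of the Lie algebras in Lemma \ref{homog}. Their derivatives along the frame are $O(\eta+e^{-r_1})$. The components of the curvature tensor in an orthonormal frame are universal polynomials in the structure functions and their first derivatives along the frame. So Lemma \ref{homog} shows that $g'$ is pinched once $\eta$ is small and $r_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{thick}]
Write $d=8+k$, and let $(S_i,h_i)$ be the cross section associated above with $\gam_i$. We first choose $\rho$, using only $\gam_1$, $\gam_2$, $k$ and $\eps$.

Let $Y_0=E_{d-1}(S^1)$. This is a real hyperbolic solid torus, with $\partial_\infty Y_0=S^1\times S^{6+k}$. Take two disjoint closed balls in $S^{6+k}$, and a standard $6$-sphere in the interior of each. Multiplying by $S^1$ gives disjoint embeddings
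\[
S_i\times D^k\subset\partial_\infty Y_0\qquad(i=1,2),
\]
where $D^k=\{|w|\le1\}$. We arrange that $\gam_1$ and $\gam_2$ map to the same generator of $\pi_1(\overline Y_0)$. Choose a metric on $\partial_\infty Y_0$ that restricts to $h_i+|dw|^2$ on $S_i\times D^k$, and use it to modify the metric of $Y_0$ as in Lemma \ref{warp}.

For large $r_1$, formula \eqref{polar} describes the metric of $Y_0$ on a neighborhood of each of the two disjoint sets
\[
U_i=S_i\times\{x^2+|w|^2\le e^{-2r_1}\}.
\]
Fix such an $r_1$, large enough for Lemma \ref{interp} to apply to $\gam_1$ and $\gam_2$. It gives metrics $g_i'$ and constants $R_i$. Choose $\rho$ so that $\{r\le R_i\}$ lies in the open $\rho$-neighborhood of the core of $X/\langle\gam_i\rangle$ for $i=1,2$.

\medskip

Now let $\Lam_n$ have width $\rho$. Each $M_i$ contains $n+1$ disjoint tubes, and each of these is the $a$-fold cyclic cover of the $\rho$-neighborhood of the core of $X/\langle\gam_i\rangle$. From each tube remove the core and the set $\{r<r_1\}$, and on $\{r_1\le r\le R_i\}$ replace the metric by the lift of $g_i'$. The result is a compact pinched manifold $M_i^\circ$. Its boundary consists of $n+1$ copies of the $a$-fold cover $\widetilde S_i$ of $S_i$, and near each of them the metric is $dr^2+e^{2r}h_i$. Since the cores have codimension $7$, we have $\pi_1(M_i^\circ)=\Del_i$.

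Let $J$ be the $a$-fold cyclic cover of $Y_0\smallsetminus\operatorname{int}(U_1\cup U_2)$. Its boundary is $(\widetilde S_1\sqcup\widetilde S_2)\times S^k_+$. Take copies $J_0,\dots,J_n$ of $J$, and form
\[
Y=E_k(M_1^\circ)\ \cup\ J_0\cup\dots\cup J_n\ \cup\ E_k(M_2^\circ)
\]
by attaching $J_l$ to the $l$-th boundary component of each $E_k(M_i^\circ)$. By \eqref{polar}, the metrics on the two sides of each seam are given by the same formula. So $Y$ is a smooth pinched Riemannian manifold. The gluing maps extend smoothly to infinity, so the compactifications of the pieces fit together and $Y$ is asymptotically hyperbolic.

Removing the two half-disc bundles $U_i$ along the boundary of $\overline Y_0$ does not change its homotopy type. Hence $\pi_1(J_l)\cong\Z$, and both boundary components of $J_l$ carry this group. In $\pi_1(M_i^\circ)$ its generator becomes $\delta_{i,l}$, up to conjugacy. Van Kampen's theorem gives $\pi_1(Y)=\Lam_n$.

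\medskip

Finally, $\partial_\infty Y$ is made of the pieces $M_i^\circ\times S^{k-1}$ and $n+1$ copies of $S^1\times\Omega$, glued along copies of $\widetilde S_i\times S^{k-1}$. Here $\Omega$ is the complement in $S^{6+k}$ of open tubular neighborhoods of the two $6$-spheres.

If $k\ge3$, then $S^{k-1}$ and $\Omega$ are simply connected. So each of these pieces and seams includes into the corresponding piece or seam of $\overline Y$ by an isomorphism on $\pi_1$. This proves (1).

If $k=1$, then $\Omega$ consists of two balls and one copy of $S^6\times[0,1]$. For each $i$, one of the two copies of $M_i^\circ$ is closed up by copies of $S^1\times D^7$, which gives a component with fundamental group $\Del_i$. The remaining copies of $M_1^\circ$ and $M_2^\circ$ are joined by $n+1$ copies of $S^1\times S^6\times[0,1]$, which gives a component with fundamental group $\Lam_n$. This proves (2).
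\end{proof}

\section{Hyperbolization}\label{sec:hyp}

Let $K$ be a compact connected smooth manifold with boundary $N$. Triangulate $K$, cone off each component of $N$, and apply strict hyperbolization, that is, Gromov's construction followed by that of Charney--Davis \cite{CD}. This gives a closed aspherical pseudomanifold $\widehat P$. Deleting small open neighborhoods of the cone points leaves the \emph{relative strict hyperbolization} $P$ of $K$, a compact manifold with boundary $N$; see \cite{Bel07} or \cite[\S3]{LR2}. It depends on the choice of a Charney--Davis hyperbolizing piece.

\begin{thm}[Ontaneda {\cite[\S11]{Ont}}]\label{ont}
Suppose that the fundamental group of each component of $N$ has trivial Whitehead group. Let $h$ be a metric on $N$, and let $\eps>0$ and $r_0\in\R$. For a suitable hyperbolizing piece, $P$ admits a smooth structure and a Riemannian metric with sectional curvature in $[-1-\eps,-1+\eps]$ in which a collar of $\partial P$ is isometric to
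\[
\big(N\times[r_*,r_*+1],\ dr^2+e^{2r}h\big)
\]
for some $r_*\ge r_0$, with $\partial P=N\times\{r_*\}$.
\end{thm}

This is what the proof of \cite[Thm.\ A]{Ont} establishes, by way of \cite[\S8.5]{Ont}, before a cusp is attached. That theorem assumes $N$ to be almost flat, but the assumption serves only to supply the cusp and the vanishing of the Whitehead group. The construction is used for general $N$ in \cite[Thm.\ 1.1]{Bel13} and \cite{NP}.

\begin{thm}[Lafont--Ruffoni]\label{LR}
With the notation above:
\begin{enumerate}
\item the group $\pi_1(\widehat P)$ is hyperbolic and virtually embeds in a right-angled Artin group \cite{LR1};
\item if every component of $N$ has residually finite fundamental group, then $\pi_1(P)$ is residually finite \cite{LR2}.
\end{enumerate}
\end{thm}

Part (2) relies on the appendix to \cite{LR2} by Groves and Manning. Both parts apply to the large hyperbolizing pieces that Theorem \ref{ont} requires, and they are used together with Ontaneda's smoothing in \cite[\S1]{LR1} and \cite[\S5]{LR2}.

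\begin{prop}\label{cap}
Let $Y$ be a connected pinched asymptotically hyperbolic manifold of dimension $d\ge9$. Suppose that each component of $N=\partial_\infty Y$ has torsion-free hyperbolic fundamental group. Then there is a closed pinched $d$-manifold $V$ such that $\pi_1(V)$ is large and contains $\pi_1(Y)$. If moreover $N$ is connected and $\pi_1(N)\to\pi_1(\overline Y)$ is an isomorphism of residually finite groups, then $\pi_1(V)$ is residually finite.
\end{prop}

\begin{proof}
By Lemma \ref{warp}, with $r=-\log x$, we may assume that the ends of $Y$ are $N\times[r_0-1,\infty)$ with a metric $dr^2+e^{2r}h$. Torsion-free hyperbolic groups have trivial Whitehead group \cite{BLR}. So Theorem \ref{ont} applies to $K=\overline Y$ and gives $P$ and $r_*$. Let $W$ be $Y$ with $\{r>r_*\}$ removed, and let $V=W\cup_NP$. The metrics match along $N$, so $V$ is closed and pinched.

The boundary of $W$ is strictly convex. Each nontrivial element of $\pi_1(W)=\pi_1(Y)$ is therefore represented by a nonconstant geodesic loop in $W$. By the Cartan--Hadamard theorem this loop is essential in $V$. So $\pi_1(Y)$ injects.

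Collapsing $W$ to a point gives $\widehat P$ with its cone points identified. Hence $\pi_1(V)$ maps onto $\pi_1(\widehat P)$. The latter group is not virtually cyclic, since $\widehat P$ is a finite aspherical complex with $H_d(\widehat P;\Z/2)\ne0$. By Theorem \ref{LR}(1), it has a finite index subgroup that is a nonabelian subgroup of a right-angled Artin group. Such a subgroup maps onto $F_2$ \cite{AM}, so $\pi_1(V)$ is large.

Under the last hypothesis, van Kampen's theorem gives $\pi_1(V)=\pi_1(P)$, and Theorem \ref{LR}(2) applies.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

A pinched metric can be rescaled to have curvature in $[-(4+\eps)/(1-\eps),-1]$. Since $\eps$ is arbitrary, it is enough to find pinched examples.

\begin{proof}[Proof of Theorem \ref{convex}]
Take $\rho$ from Proposition \ref{thick}, a group $\Lam_n$ of width $\rho$, and the resulting manifold $Y$. Use Lemma \ref{warp} to give the ends the form $dr^2+e^{2r}h$, and cut them off at a large value of $r$. This leaves a compact pinched manifold with strictly convex boundary and fundamental group $\Lam_n$. In particular $\Lam_n$ is torsion-free and hyperbolic and has a finite $K(\pi,1)$. Its other properties are given by Proposition \ref{groups}.
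\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $d=9$ or $d\ge11$, and take $Y$ as in Proposition \ref{thick}. The groups $\Del_1$, $\Del_2$ and $\Lam_n$ are torsion-free and hyperbolic. So Proposition \ref{cap} gives a closed pinched $d$-manifold $V_d$ whose fundamental group is large and contains $\Lam_n$. By Proposition \ref{groups}, this group is nonlinear, and it is residually finite when $d\ge11$.

For $d=10$, apply Proposition \ref{cap} to $E_1(V_9)$, whose boundary at infinity is two copies of $V_9$. The resulting group is large and contains $\pi_1(V_9)$, so it is nonlinear.

A large group has a finite index subgroup that maps onto $F_n$. Nonlinearity, largeness and residual finiteness all pass to finite index subgroups, so the corresponding finite cover has every required property.
\end{proof}

The fundamental groups of all these closed manifolds satisfy the hypothesis of the next proposition, which is inherited by finite index subgroups.

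\begin{prop}\label{sharp}
Let $V$ be a closed negatively curved Riemannian manifold. Suppose that torsion-free cocompact lattices $\Del_1,\Del_2$ of $G$ embed in $\pi_1(V)$, and that two elements $\delta_i\in\Del_i$ with different translation lengths on $X$ have the same image. Then $\dim V\ge9$, and $V$ admits no metric with sectional curvature in $[-4,-1]$.
\end{prop}

\begin{proof}
If both lattices had finite index in $\pi_1(V)$, Mostow rigidity applied to their intersection would show that $\delta_1$ and $\delta_2$ have the same translation length. So one of them corresponds to a noncompact aspherical cover of $V$ with $H_8(\,\cdot\,;\Z/2)\neq0$. This forces $\dim V\ge9$.

Suppose that $V$ has a metric with curvature in $[-4,-1]$. Its complexified sectional curvature is then nonpositive \cite{Her,YZ}. By the Eells--Sampson theorem, the embedding of $\Del_i$ is induced by a harmonic map $X/\Del_i\to V$. By geometric superrigidity \cite{MSY}, this map is a totally geodesic immersion that scales the metric by a constant. The curvatures of $X$ fill out $[-4,-1]$, so the constant is $1$. The closed geodesics of $\delta_1$ and $\delta_2$ thus map to freely homotopic closed geodesics of different lengths in $V$, which is impossible.
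\end{proof}

\noindent
{\bf Remarks:} 1) Closed negatively curved manifolds of dimension at most $3$ have linear fundamental groups, by uniformization and geometrization. We do not settle dimensions $4$ through $8$, nor the case of curvature in $[-4,-1]$. By Proposition \ref{sharp}, either would need a different source of nonlinearity.

2) We do not control the exact first betti number of the closed manifolds, and we do not prove residual finiteness for them when $d=9$ or $10$. We also do not know whether the fundamental group of a closed negatively curved Riemannian manifold can fail to be residually finite.

\end{document}
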